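\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
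\newcommand{\bff}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Canonical singularities in families in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrepancies in families of varieties of characteristic $p>0$. In every dimension and for every $p$, we show that canonical singularities pass from the special fiber to the total space and to the geometric generic fiber, provided that the special fiber is Cohen--Macaulay or the generic fiber is $\bQ$-Gorenstein. This follows from precise inversion of adjunction for log discrepancies less than one, which we prove without resolution of singularities. We also treat terminal singularities that have a log resolution or are strongly $F$-regular.
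\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Kaw99} Kawamata showed that, in characteristic zero, a deformation of a canonical singularity is again canonical. Nakayama obtained the same result for terminal singularities \cite[Chapter VI]{Nak04}. Both theorems are closely tied to the \emph{precise inversion of adjunction} conjectured by Koll\'ar and Shokurov \cite[Chapter 17]{K+92}, which compares the discrepancies of a variety with those of a divisor on it. For total discrepancies this conjecture is a theorem in characteristic zero, by \cite[Corollary 1.4.5]{BCHM10} and \cite{Kwk07}. All of these proofs use resolution of singularities and Kawamata--Viehweg vanishing.

In characteristic $p>0$ the first of these tools is not known in general, and the second fails. Several substitutes have been used. Jet schemes handle local complete intersections \cite{EM04,IR17}, and the minimal model program is available in low dimension \cite{HX15,HW23}. Frobenius techniques give inversion of adjunction when the divisor is $F$-pure or strongly $F$-regular \cite{Sch09,Das15}. However, canonical singularities need not be $F$-pure, nor even Cohen--Macaulay \cite{Tot24}, and $F$-regularity does not distinguish canonical singularities from log terminal ones. In families there is the further problem that discrepancies can change under inseparable base change, see \cite{BP26}.

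We work over an algebraically closed field of characteristic $p>0$, with no restriction on $p$ or on the dimension. Our first result is a version of Kawamata's theorem.

\begin{theoremA}\textnormal{(Deformation of canonical singularities: Corollary \ref{cor.Canonical})}
Let $f:X\to T$ be a flat morphism from a normal variety to a smooth curve, and suppose that a closed fiber $X_0$ is a variety with canonical singularities. Assume that $X_0$ is $S_3$, or that the generic fiber is $\bQ$-Gorenstein. Then $K_X$ is $\bQ$-Cartier near $X_0$, and $X$ is canonical at every point of $X_0$. If $f$ is proper, then the geometric generic fiber has canonical singularities.
\end{theoremA}

In characteristic zero the $S_3$ condition is automatic. Theorem A is deduced from the following form of the Koll\'ar--Shokurov conjecture. We write $a(E;X,\Delta)$ for the log discrepancy.

\begin{theoremB}\textnormal{(Precise inversion of adjunction: Theorem \ref{thm.Inversion}, Corollary \ref{cor.Precise})}
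Let $(X,S+\Delta)$ be a pair, where $S\not\subseteq\Supp\Delta$ is a prime divisor. Let $\nu:S^\nu\to S$ be the normalization and let $\Delta_S$ be the different on $S^\nu$.
\begin{itemize}
\item[(a)] Let $0\le\eps\le1$. Then $(S^\nu,\Delta_S)$ is $\eps$-lc if and only if $a(E;X,S+\Delta)\ge\eps$ for every exceptional divisor $E$ over $X$ whose center meets $S$.
\item[(b)] For every nonempty closed subset $W\subsetneq S$,
\[
\min\{1,\mld_W(X,S+\Delta)\}=\min\{1,\mld_{\nu^{-1}W}(S^\nu,\Delta_S)\}.
\]
\end{itemize}
\end{theoremB}

Without the minimum with $1$, the equality in (b) fails already in characteristic zero \cite{NS24}. Theorem B also shows that $\eps$-lc pairs deform, see Theorem \ref{thm.Families}.

Let us describe the proof. A divisor $E$ over $X$ filters both $\sO_X$ and $\omega_X(S)$. The Cartier operator divides the index of the second filtration by $p$ and, since the index is an integer, rounds it \emph{up}. This property survives restriction to $S$, although the restricted filtration no longer comes from a valuation. We apply it to logarithmic forms, which are fixed by the Cartier operator however singular $S$ is. The outcome, Proposition \ref{prop.Key}, is a real valuation $w$ on $S$ whose log discrepancy is at most
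\[
a(E;X,S+\Delta)-1+\pi(w),
\]
where $\pi(w)$ is the infimum of the positive elements in the group generated by $1$ and the values of $w$. The term $-1+\pi(w)$ comes from the rounding, and it is what detects canonical singularities. If $\pi(w)>0$ then $w$ is divisorial. If $\pi(w)=0$ we replace $w$ by a nearby divisorial valuation, using Theorem \ref{thm.Approximation}.

This last step needs a strict inequality. For that reason our result on terminal singularities has an extra hypothesis, which always holds for threefolds by \cite{CP09}.

\begin{theoremC}\textnormal{(Deformation of terminal singularities: Corollary \ref{cor.Terminal})}
With assumptions as in Theorem A, suppose that $X_0$ is terminal, and that it has a log resolution or is strongly $F$-regular. Then $X$ is terminal at every point of $X_0$. If $f$ is proper, then the geometric generic fiber is terminal.
\end{theoremC}

\begin{remark}
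No resolution of $X$ or of the generic fiber is assumed in Theorem C. In Theorems A and C we do not claim that the conclusion spreads from the geometric generic fiber to a Zariski open set of fibers. It does so whenever the geometric generic fiber has a log resolution.
\end{remark}

Our methods leave the following open.

\begin{question}
Does Theorem C hold for every terminal $X_0$? Is a deformation of a canonical singularity that is not $S_3$ always $\bQ$-Gorenstein?
\end{question}

\subsection{Organization}
Section \ref{sec.Notation} fixes conventions and recalls the Cartier operator. In Section \ref{sec.Valuations} we compare log discrepancies of real and divisorial valuations. Section \ref{sec.Restriction} contains the restriction argument, and Section \ref{sec.Applications} derives Theorems A, B and C. The Appendix proves three auxiliary statements by standard methods.

\section{Notation and setup}\label{sec.Notation}

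\begin{notation}
The field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral, separated and of finite type over $k$. A \emph{pair} $(X,\Delta)$ is a normal variety with an effective $\bQ$-divisor such that $K_X+\Delta$ is $\bQ$-Cartier. A \emph{divisor over $X$} is a prime divisor on a normal variety that is proper and birational over $X$. Its \emph{center} is its image in $X$.

A pair is \emph{$\eps$-lc} if $a(E;X,\Delta)\ge\eps$ for every divisor $E$ over $X$, exceptional or not. Thus $X$ is canonical exactly when $(X,0)$ is $1$-lc. Being canonical or terminal \emph{at a point} refers to the divisors whose center contains that point. Finally, $\mld_W(X,\Delta)$ is the infimum of $a(E;X,\Delta)$ over the divisors with center in $W$. It is declared to be $-\infty$ if that infimum is negative.
\end{notation}

\begin{definition}
A pair $(X,\Delta)$ is \emph{uniformly klt} if for every affine open $U\subseteq X$ and every $0\ne g\in\sO_X(U)$ there is a rational $c>0$ such that $(U,\Delta+c\Div g)$ is log canonical.
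\end{definition}

\begin{remark}\label{rem.Uniform}
Suppose that $X$ is $\bQ$-Gorenstein and strongly F-regular. Then $(U,c\Div g)$ is strongly $F$-regular for small $c$, hence klt \cite{HW02}. So $X$ is uniformly klt; in particular smooth varieties are. A klt variety $X$ with a log resolution $Y$ is also uniformly klt, because $a(E;X,0)\ge c_0\,a(E;Y,0)$ for some $c_0>0$ and all $E$.
\end{remark}

Let $K$ be a function field over $k$ of transcendence degree $n$, and put $\omega_K=\Omega^n_{K/k}$. For $\bff=(f_1,\dots,f_n)\in(K^\times)^n$ we write
\[
\dlog\bff=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}.
\]
This form is nonzero exactly when $\bff$ is a \emph{$p$-basis}, that is, when every $g\in K$ is uniquely a sum $\sum_\beta g_\beta^p\,\bff^\beta$ over $\beta\in\{0,\dots,p-1\}^n$. The Cartier operator $C:\omega_K\to\omega_K$, see \cite[Section 1.3]{BK05}, is given in \emph{every} $p$-basis by
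\begin{equation}\label{eq.Cartier}
C(g\dlog\bff)=g_0\dlog\bff .
\end{equation}
It is additive, it satisfies $C(g^p\xi)=gC(\xi)$, and it fixes every $\dlog\bff$.

\begin{lemma}\label{lem.Cartier}
The Cartier operator has the following properties.
\begin{itemize}
\item[(a)] If $L/K$ is finite separable, then $C$ commutes with $\omega_K\subseteq\omega_L$ and with $\Tr:\omega_L\to\omega_K$.
\item[(b)] On $K(z)$ we have $C\big(\sum_j z^j\xi_j\wedge\dlog z\big)=\sum_j z^jC(\xi_{pj})\wedge\dlog z$ for $\xi_j\in\omega_K$.
\item[(c)] If $S$ is a prime divisor on a normal variety, then $C$ commutes with the residue map on forms with at most a simple pole along $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Use \eqref{eq.Cartier}. For (a), a $p$-basis of $K$ is one of $L$, and $\Tr(g^p)=\Tr(g)^p$. For (b), adjoin $z$ to a $p$-basis of $K$. For (c), take a uniformizer along $S$ together with lifts of a $p$-basis of $k(S)$. These are \'etale coordinates at the generic point of $S$, so the $g_\beta$ are regular there when $g$ is. The expansion of $g$ then restricts to that of $g|_S$.
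\end{proof}

\section{Log discrepancies of real valuations}\label{sec.Valuations}

By a \emph{valuation} of $K$ we mean a real valuation that is trivial on $k$. We call it \emph{divisorial} if it is trivial or a positive real multiple of some $\ord_E$. By Zariski's theorem, a discrete valuation is divisorial if its residue field has transcendence degree $n-1$ \cite[Lemma 2.45]{KM98}.

\subsection{Weights and the Cartier operator}

\begin{definition}
For a valuation $w$ of $K$ and $\xi\in\omega_K$, set
\[
A_w(\xi)=\sup\{\,w(\xi/\dlog\bff)\;:\;\bff\text{ is a $p$-basis of }K\,\}\in\bR\cup\{\infty\}.
\]
A \emph{weight} for $w$ is a function $\alpha:\omega_K\to\bR\cup\{\infty\}$ that is finite on nonzero forms and satisfies $\alpha(g\xi)=w(g)+\alpha(\xi)$. It is \emph{compatible} if $\alpha(C\xi)\ge\alpha(\xi)/p$ for all $\xi$.
\end{definition}

Either $A_w$ is a weight, in which case we say that it is \emph{finite}, or it is identically $\infty$. The function $A_w$ is the additive form of Temkin's K\"ahler seminorm \cite{Tem16}; compare also \cite{JM12,MN15}. The idea of describing log discrepancies of valuations through Frobenius, as in (a) and (b) below, is due to Canton \cite{Can20}.

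\begin{lemma}\label{lem.Weights}
Let $w$ be a valuation of $K$.
\begin{itemize}
\item[(a)] Every compatible weight $\alpha$ satisfies $\alpha\ge A_w$.
\item[(b)] If $A_w$ is finite, then it is compatible.
\item[(c)] If $w=\lambda\ord_E$ with $\lambda>0$, then $A_w(\xi)=\lambda(\ord_E\xi+1)$.
\item[(d)] If $w$ is discrete and $A_w$ is finite, then $w$ is divisorial.
\end{itemize}
\end{lemma}

\begin{proof}
Since $C$ fixes $\dlog\bff$, a compatible weight has $\alpha(\dlog\bff)\ge0$. This gives (a). For (c), each $\dlog\bff$ has at most a simple pole along $E$, and the pole occurs for coordinates adapted to $E$.

Suppose that $A_w$ is finite and let $\eps>0$. Choose a $p$-basis with $0\le A_w(\dlog\bff)\le\eps$, and put $D_i=f_i\,\partial/\partial f_i$. Replacing $f_i$ by $g\in K^\times$ turns $\dlog\bff$ into $(D_ig/g)\dlog\bff$. This form has $A_w\ge0$, and so $w(D_ig)\ge w(g)-\eps$. As
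\[
g_\beta^p\,\bff^\beta=\prod_{i=1}^n\big(1-(D_i-\beta_i)^{p-1}\big)\,g,
\]
we obtain
\begin{equation}\label{eq.Orthogonal}
w(g_\beta^p\,\bff^\beta)\ge w(g)-n(p-1)\eps .
\end{equation}
Taking $\beta=0$ gives $pA_w(C\xi)\ge A_w(\xi)-(n(p-1)+1)\eps$ for all $\xi$. Letting $\eps\to0$ proves (b).

If $w$ is discrete, the supremum defining $A_w$ is attained and we may take $\eps=0$. Then \eqref{eq.Orthogonal} says that $w(g)=\min_\beta w(g_\beta^p\bff^\beta)$. At least $p^{n-1}$ of the monomials $\bff^\beta$ have the same value modulo $p\,w(K^\times)$. Divide them by one of their number and multiply by suitable $p$th powers. This produces $p^{n-1}$ units whose images in the residue field $\kappa$ are linearly independent over $\kappa^p$. Since $k$ is perfect, $\kappa$ has transcendence degree at least $n-1$, which proves (d).
\end{proof}

For a pluricanonical form $\theta=g\xi^{m}$ we set $A_w(\theta)=w(g)+mA_w(\xi)$. We abbreviate $A_{\ord_E}$ to $A_E$. If $\theta$ generates $\sO_X(m(K_X+\Delta))$, then (c) gives
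\begin{equation}\label{eq.Discrepancy}
a(E;X,\Delta)=\tfrac1m A_E(\theta).
\end{equation}

\subsection{Real valuations versus divisorial valuations}

We give the set of valuations of $K$ the topology generated by the sets $\{w: c_1<w(g)<c_2\}$ and $\{w:w(g)=0\}$, for $g\in K^\times$. Thus the conditions $w(g)\ge0$ and $w(g)>0$ are both open. The function $w\mapsto A_w(\xi)$ is lower semicontinuous, being a supremum of continuous functions.

\begin{definition}
A valuation $w$ is \emph{approximable} if, for every $0\neq\xi\in\omega_K$ and every real $c>A_w(\xi)$, each neighborhood of $w$ contains a divisorial valuation $w'$ with $A_{w'}(\xi)<c$.
\end{definition}

It suffices to check this for one $\xi$, and there is nothing to check unless $A_w$ is finite. We will show that all valuations are approximable. The first step concerns finite extensions.

\begin{lemma}\label{lem.GoingUp}
Let $L/K$ be finite separable, let $w$ be a valuation of $L$, and put $v=w|_K$. If $v$ is approximable, then so is $w$.
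\end{lemma}

\begin{proof}
We may assume that $w$ is nontrivial and that $A_w$ is finite. The restriction of $A_w$ to $\omega_K$ is a compatible weight, so $A_v$ is finite. By compatibility, $A_v$ and $C$ extend continuously to $\widehat\omega=\widehat K\otimes_K\omega_K$, where $\widehat K$ is the completion.

Let $w=w_1,\dots,w_r$ be the extensions of $v$, so that $\widehat K\otimes_KL=\prod_j\widehat L_j$. Let $\tau:\omega_L\to\widehat\omega$ be induced by the trace of $\widehat L_1/\widehat K$. Choose $e_i\in L$ converging to $(1,0,\dots,0)$. Then $\Tr(e_i\xi)$ and $\Tr(e_i^p\xi)$ both converge to $\tau(\xi)$. Since $\Tr(e_iC\xi)=C\Tr(e_i^p\xi)$, we get $\tau C=C\tau$. The local trace is bounded and nonzero, so
\[
\delta=\inf_{\xi\ne0}\big(A_v(\tau\xi)-A_w(\xi)\big)
\]
is a real number.

We claim that $\delta\le0$. Fix $\eps>0$ and $\xi_0\neq 0$ with $A_v(\tau\xi_0)<A_w(\xi_0)+\delta+\eps$. For $\eta=\tau(b\xi_0)$ with $b\in K^\times$, we have
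\[
A_v(C\eta)-\delta\ \ge\ A_w(C(b\xi_0))\ \ge\ \tfrac1pA_w(b\xi_0)\ \ge\ \tfrac1p\big(A_v(\eta)-\delta-\eps\big).
\]
These forms $\eta$ are dense in $\widehat\omega$, so the inequality between the outer terms holds for all $\eta$. As $\eps$ is arbitrary, $A_v-\delta$ is a compatible weight. The claim now follows from Lemma \ref{lem.Weights}(a).

Taking $\xi=e_i\xi_0$ with $i\gg0$, we obtain
\begin{equation}\label{eq.Peak}
A_v(\Tr\xi)<A_w(\xi)+\eps,\qquad A_v(\Tr\xi)<A_{w_j}(\xi)\quad\text{for }j>1 .
\end{equation}
By hypothesis there is a net of nontrivial divisorial valuations $v_\mu\to v$ with $\limsup A_{v_\mu}(\Tr\xi)\le A_v(\Tr\xi)$. Each $v_\mu$ has an extension $u_\mu$ to $L$, necessarily divisorial, with
\[
A_{u_\mu}(\xi)\le A_{v_\mu}(\Tr\xi).
\]
Indeed, after multiplying $\xi$ by an element of $K^\times$ we may assume that the right side is $0$, so that $\Tr\xi$ has a pole at $v_\mu$. The trace of a regular form is regular, so $\xi$ has a pole at some extension of $v_\mu$.

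Pass to a universal subnet. If $g\in L^\times$ has minimal polynomial $\sum b_iZ^i$ over $K$, then two of the terms $b_ig^i$ have the same finite value under $u_\mu$. Hence $(j-i)u_\mu(g)=v_\mu(b_i/b_j)$ for some $i<j$, and we may take $(i,j)$ to be eventually constant. It follows that $u_\mu$ converges, in our topology, to a valuation $u$ of $L$ extending $v$. Lower semicontinuity gives $A_u(\xi)\le A_v(\Tr\xi)$. By \eqref{eq.Peak} we conclude that $u=w$ and that $\limsup A_{u_\mu}(\xi)<A_w(\xi)+\eps$. The last inequality then holds for every nonzero form in place of $\xi$, and $\eps$ was arbitrary.
\end{proof}

For a valuation $v$ of $K$ and $r\in\bR$, the \emph{Gauss extension} $v_r$ to $K(z)$ is given by $v_r(\sum b_jz^j)=\min_j(v(b_j)+jr)$.

\begin{lemma}\label{lem.Gauss}
We have $A_{v_r}(\xi\wedge\dlog z)=A_v(\xi)$ for $\xi\in\omega_K$. If $v$ is nontrivial and approximable, then $v_r$ is approximable.
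\end{lemma}

\begin{proof}
The $p$-bases $(\bff,z)$ give the inequality $\ge$. Conversely, if $A_v$ is finite, let $\alpha$ be the weight for $v_r$ with
\[
\alpha\Big(\sum_j z^j\xi_j\wedge\dlog z\Big)=\min_j\big(A_v(\xi_j)+jr\big).
\]
Every form has this shape after multiplication by a $p$th power. So $\alpha$ is compatible by Lemma \ref{lem.Cartier}(b), and Lemma \ref{lem.Weights}(a) gives $\le$.

Let $v'$ be a nontrivial divisorial valuation close to $v$. If $lr=v(b)$ for some $b\in K^\times$ and some integer $l>0$, fix such a relation and put $r'=v'(b)/l$. Otherwise choose any $r'\in\bQ\cdot v'(K^\times)$ close to $r$. In both cases $v'_{r'}$ is divisorial. On any prescribed finite set of Laurent monomials $b'z^j$, its values are close to those of $v_r$ and vanish whenever those do. Apply this to the quotients of the terms in the numerators and denominators of finitely many rational functions. We see that $v'_{r'}$ can be put in any neighborhood of $v_r$. The first statement completes the proof.
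\end{proof}

The next lemma uses the contraction of the line by generic translations from \cite[Chapter 6]{Ber90}.

\begin{lemma}\label{lem.Translation}
Let $w$ be a valuation of $K=K_0(x)$ that is nontrivial on $K_0$. Let $U$ be a neighborhood of $w$, and let $\xi=\eta\wedge dx$ with $0\ne\eta\in\omega_{K_0}$. Then there are $w'\in U$ and a nonconstant separable polynomial $\phi\in K_0[x]$ such that $A_{w'}(\xi)\le A_w(\xi)$ and $w'|_{K_0(\phi)}$ is a Gauss extension of $w|_{K_0}$.
\end{lemma}

\begin{proof}
Extend $w$ to $\overline{K_0}(x)$. We may assume that $U$ is defined by the values of finitely many rational functions, one of which is $x$. Let $b_1,\dots,b_s\in\overline{K_0}$ be their zeros and poles, and put $r=\max_iw(x-b_i)$. Let $\sigma:K\to K(z)$ be the $K_0$-embedding with $\sigma(x)=x+z$, and set $w'=w_r\circ\sigma$. The same formula defines $w'$ on $\overline{K_0}(x)$, where
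\[
w'(x-b)=\min\{w(x-b),r\}\qquad\text{for all }b\in\overline{K_0}.
\]
In particular $w'\in U$.

We have $\sigma(\xi)\wedge\dlog z=\xi\wedge\dlog z$. So for every $p$-basis $\bff$ of $K$,
\[
w'\Big(\frac{\xi}{\dlog\bff}\Big)=w_r\Big(\frac{\xi\wedge\dlog z}{\dlog(\sigma\bff,z)}\Big)\le A_{w_r}(\xi\wedge\dlog z)=A_w(\xi),
\]
by Lemma \ref{lem.Gauss}. Hence $A_{w'}(\xi)\le A_w(\xi)$.

The separable closure of $K_0$ is dense in $\overline{K_0}$, so it contains an element $b_0$ with $w(x-b_0)\ge r$. Then $w'(x-b)=\min\{w(b_0-b),r\}$ for all $b$. In other words, $w'$ is a Gauss extension in the variable $x-b_0$. Let $\phi$ be the minimal polynomial of $b_0$ over $K_0$. Its expansion in $x-b_0$ has no constant term, so $w'(\phi-b)=\min\{w'(\phi),w(b)\}$ for all $b\in\overline{K_0}$. Thus $w'$ restricts to a Gauss extension in the variable $\phi$.
\end{proof}

\begin{theorem}\label{thm.Approximation}
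Every valuation of a function field over $k$ is approximable.
\end{theorem}

\begin{proof}
We use induction on the transcendence degree, the case $K=k$ being trivial. Choosing a separating transcendence basis and applying Lemma \ref{lem.GoingUp}, we may assume that $K=K_0(x)$. If $w$ is trivial on $K_0$, then it is divisorial.

Otherwise, let $U$ be an open neighborhood of $w$ and take $\xi$, $w'$ and $\phi$ as in Lemma \ref{lem.Translation}. By induction and Lemma \ref{lem.Gauss}, the restriction of $w'$ to $K_0(\phi)$ is approximable. The extension $K/K_0(\phi)$ is finite separable, so $w'$ is approximable by Lemma \ref{lem.GoingUp}. Since $w'\in U$ and $A_{w'}(\xi)\le A_w(\xi)$, the theorem follows.
\end{proof}

\section{Restriction of divisorial filtrations}\label{sec.Restriction}

\begin{notation}\label{not.Local}
Let $(X,S+\Delta)$ be a pair with $X=\Spec R$ affine and $S=\Spec\bar R$ a prime divisor not contained in $\Supp\Delta$. Let $m>0$ be such that $m(K_X+S+\Delta)$ is Cartier, and assume that it has a global generator $\theta$. By the definition of the different \cite[Section 4.1]{Kol13}, the residue $\bar\theta$ of $\theta$ generates $\sO_{S^\nu}(m(K_{S^\nu}+\Delta_S))$. For a valuation $w$ of $k(S)$ we put $a_w=\frac1mA_w(\bar\theta)$.

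Let $E\ne S$ be a divisor over $X$ whose center $Z$ meets $S$, and put $a=a(E;X,S+\Delta)$. For $j\in\bZ$ define
\[
\fa_j=\{g\in R:\ord_Eg\ge j\},\qquad M_j=\{\xi\in H^0(X,\omega_X(S)):A_E(\xi)\ge j\}.
\]
Let $\fb_j\subseteq\bar R$ be the image of $\fa_j$, let $N_j=\Res(M_j)\subseteq\omega_{k(S)}$, and let $N=\bigcup_jN_j$.
\end{notation}

The ideal $\fb_1$ is nonzero and its zero set is $Z\cap S$. The $\bar R$-module $N$ is nonzero because $X$ is affine.

\begin{lemma}\label{lem.Filtration}
In the situation of Notation \ref{not.Local}, the following hold for all $i,j\in\bZ$.
\begin{itemize}
\item[(a)] $\fb_iN_j\subseteq N_{i+j}$.
\item[(b)] $C^e(N_j)\subseteq N_{\lceil j/p^e\rceil}$ for all $e>0$.
\item[(c)] If $\zeta\in N_j$, then $\zeta^m/\bar\theta\in\fb_{m(j-a)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear. A form lies in $H^0(X,\omega_X(S))$ if and only if $A_S\ge0$ and $A_D>0$ for all other prime divisors $D\subset X$. By Lemma \ref{lem.Weights}(b), the operator $C$ preserves these conditions. The weight $A_E$ is compatible and takes integer values, so $C^e(M_j)\subseteq M_{\lceil j/p^e\rceil}$. Now (b) follows from Lemma \ref{lem.Cartier}(c).

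If $\xi\in M_j$, then $\xi^m/\theta\in R$ because $\Delta\ge0$. By \eqref{eq.Discrepancy}, its order along $E$ is $mA_E(\xi)-ma\ge m(j-a)$. Restricting to $S$ gives (c).
\end{proof}

Let $\sV$ be the set of semivaluations $w:\bar R\to[0,\infty]$ with $w(\fb_j)\ge j$ for all $j$. Here the prime ideal $w^{-1}(\infty)$ is allowed to be nonzero. We give $\sV$ the topology of pointwise convergence, in which it is compact. By Lemma \ref{lem.Izumi}, $\sV$ contains a valuation $v_0$ of $k(S)$.

For $0\ne h\in\bar R$ let $o(h)=\max\{j:h\in\fb_j\}$, which is at most $v_0(h)$. The spectral radius formula \cite[Theorem 1.3.1]{Ber90}, applied to the completion of $\bar R$ for the norm $\exp(-o)$, states that
\begin{equation}\label{eq.Spectral}
\bar o(h):=\lim_{l\to\infty}\frac{o(h^l)}{l}=\min_{w\in\sV}w(h).
\end{equation}

For $\gamma\in\bR$ we write $\langle\gamma\rangle=\lceil\gamma\rceil-\gamma\in[0,1)$. This is a lower semicontinuous function on $\bR/\bZ$.

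\begin{lemma}\label{lem.Rounding}
Let $\bff$ be a $p$-basis of $k(S)$, and write $\bar\theta/(\dlog\bff)^m=P/Q$ with $P,Q\in\bar R$. Let $0\ne h\in\bar R$ be such that $h\dlog\bff\in N$. If $w\in\sV$ satisfies $w(h)=\bar o(h)$ and $w(Q)<\infty$, then
\[
\tfrac1m\big(w(P)-w(Q)\big)+\langle\bar o(h)\rangle\le a .
\]
\end{lemma}

\begin{proof}
Put $\zeta=h\dlog\bff$, and choose $l$ with $\zeta\in N_l$. For $q=p^e$ we have
\[
C^e(h^{q-1}\zeta)=C^e(h^q\dlog\bff)=\zeta .
\]
By Lemma \ref{lem.Filtration}(a) and (b), $\zeta$ therefore lies in $N_{\lceil(o(h^{q-1})+l)/q\rceil}$. The fraction tends to $\bar o(h)$ as $e\to\infty$, so it eventually exceeds $\lceil\bar o(h)\rceil-1$. Hence $\zeta\in N_j$ for $j=\lceil\bar o(h)\rceil$.

By Lemma \ref{lem.Filtration}(c), we have $h^mQ=yP$ with $y\in\fb_{m(j-a)}$. Applying $w$ gives $m\,\bar o(h)+w(Q)\ge m(j-a)+w(P)$, which is the assertion.
\end{proof}

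For a valuation $w$ of $k(S)$, let $\pi(w)$ be the infimum of the positive elements of $\bZ+w(k(S)^\times)$. It is either $0$ or the reciprocal of a positive integer. A nonempty closed subsemigroup of $\bR/\bZ$ is a subgroup, so $w(\bar R\setminus0)$ and $w(k(S)^\times)$ have the same closure in $\bR/\bZ$. Consequently
\begin{equation}\label{eq.Pi}
\sup_{0\ne g\in\bar R}\langle w(g)\rangle=1-\pi(w).
\end{equation}

Lemma \ref{lem.Rounding} concerns one $p$-basis at a time, and the semivaluation in it depends on $h$. We now find a single valuation for which all of these inequalities hold.

\begin{proposition}\label{prop.Key}
In the situation of Notation \ref{not.Local}, there is a valuation $w\in\sV$ of $k(S)$ with
\[
a_w\le a-1+\pi(w).
\]
\end{proposition}

\begin{proof}
Suppose not. Choose $0\ne g_0\in\bar R$ such that $S$ is smooth on $\{g_0\ne0\}$ and $\bar\theta$ generates $\omega_S^m$ there. Consider the compact set
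\[
\sV_0=\{w\in\sV:w(g_0)\le v_0(g_0)+1\}.
\]

\emph{Step 1: a finite cover.} Consider data $(\bff,P,Q,g)$, where $\bff,P,Q$ are as in Lemma \ref{lem.Rounding} and $0\ne g\in\bar R$. To such data we attach the set of $w\in\sV$ with
\begin{equation}\label{eq.Open}
w(Q)<\infty,\qquad w(g)<\infty,\qquad\tfrac1m\big(w(P)-w(Q)\big)+\langle w(g)\rangle>a .
\end{equation}
It is open because $\langle\,\cdot\,\rangle$ is lower semicontinuous. We claim that these sets cover $\sV_0$.

If $w\in\sV_0$ is a valuation, then $a_w+1-\pi(w)>a$ by assumption. So suitable data exist by the definition of $a_w$ and \eqref{eq.Pi}. Otherwise $\fp=w^{-1}(\infty)$ is a nonzero prime not containing $g_0$. As $k$ is perfect, there are $f_1,\dots,f_n\in\bar R$, where $n=\dim S$, such that $f_1\in\fp$ and $df_1\wedge\dots\wedge df_n$ generates $\omega_S$ at $\fp$. Then $\bar\theta/(\dlog\bff)^m$ is $(f_1\cdots f_n)^m$ times a unit at $\fp$. We may thus take $P\in\fp$, $Q\notin\fp$ and $g=1$. This proves the claim.

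Fix finitely many data whose open sets cover $\sV_0$. Let $g_1,\dots,g_r$ be nonzero elements of $\bar R$ that include all of their entries $P$, $Q$ and $g$. We also include, for each of their $p$-bases $\bff$, an element $c$ with $c\dlog\bff\in N$.

\emph{Step 2: a concave function.} For $t\in\bR_{>0}^{r+1}$ set
\[
\Psi(t)=\min_{w\in\sV}\ \sum_{i=0}^rt_i\,w(g_i).
\]
This function is finite, since $v_0\in\sV$, and it is concave and homogeneous of degree one. If $w$ attains the minimum at $t$, then the vector $(w(g_i))_i$ is finite and is a supergradient of $\Psi$ at $t$.

A concave function is differentiable almost everywhere. Moreover, supergradients at points converging to a point of differentiability converge to the gradient there \cite[Sections 24 and 25]{Roc70}. Choose a point $t$ of differentiability with $t_0>\sum_{i\ge1}t_iv_0(g_i)$, and let $w$ attain the minimum at $t$. Then
\[
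t_0\,w(g_0)\le\Psi(t)\le\sum_{i\ge0}t_i\,v_0(g_i)<t_0\big(v_0(g_0)+1\big),
\]
so $w\in\sV_0$. Thus $w$ satisfies \eqref{eq.Open} for one of the chosen data $(\bff,P,Q,g)$. Say $g=g_l$.

\emph{Step 3: integral points.} Choose vectors $s^{(j)}\in\bZ_{>0}^{r+1}$ whose directions converge to that of $t$. After replacing them by suitable multiples, we may assume that their lengths tend to infinity and that $\Psi(s^{(j)})\to0$ in $\bR/\bZ$. Let $t^{(j)}$ be obtained from $s^{(j)}$ by adding $1$ to the $l$th coordinate. Let $u_j$ and $w_j$ attain the minimum at $s^{(j)}$ and $t^{(j)}$, respectively. By Step 2 and homogeneity, both $u_j(g_i)$ and $w_j(g_i)$ converge to $w(g_i)$ for every $i$. Since
\[
w_j(g)\le\Psi(t^{(j)})-\Psi(s^{(j)})\le u_j(g),
\]
we get $\Psi(t^{(j)})\to w(g)$ in $\bR/\bZ$.

Put $h_j=\prod_ig_i^{t^{(j)}_i}$. All exponents are positive, so $h_j\dlog\bff\in N$. By \eqref{eq.Spectral} we have $w_j(h_j)=\Psi(t^{(j)})=\bar o(h_j)$. Lemma \ref{lem.Rounding} now gives
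\[
\tfrac1m\big(w_j(P)-w_j(Q)\big)+\langle\Psi(t^{(j)})\rangle\le a .
\]
Let $j\to\infty$. By lower semicontinuity of $\langle\,\cdot\,\rangle$, this contradicts \eqref{eq.Open}.
\end{proof}

The bound in Proposition \ref{prop.Key} cannot be improved.

\begin{example}
Let $X=\Spec k[x,y]$, $S=\{y=0\}$, $E=\{y=x^b\}$ and $\Delta=\delta E$, so that $a=1-\delta$. Then $\fb_j=(x^{bj})$ and $\Delta_S=b\delta\cdot\{0\}$. If $b\delta\le1$, the smallest log discrepancy of a valuation in $\sV$ is attained at $w=\frac1b\ord_x$. It equals $(1-b\delta)/b=a-1+\pi(w)$.
\end{example}

\section{Applications to inversion of adjunction and to families}\label{sec.Applications}

\subsection{Precise inversion of adjunction}

\begin{theorem}\label{thm.Inversion}
Let $(X,S+\Delta)$ be as in Theorem B. Let $E\ne S$ be a divisor over $X$ whose center $Z$ meets $S$, and put $a=a(E;X,S+\Delta)$. Assume that $a<1$, or that $a=1$ and $(S^\nu,\Delta_S)$ is uniformly klt. Then there is a divisor $F$ over $S^\nu$ with center in $\nu^{-1}(Z\cap S)$ such that
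\[
a(F;S^\nu,\Delta_S)\le a\qquad\text{or}\qquad a(F;S^\nu,\Delta_S)<0 .
\]
\end{theorem}

\begin{proof}
After shrinking $X$ around a point of $Z\cap S$, we are in the situation of Notation \ref{not.Local}. Let $w$ be the valuation of Proposition \ref{prop.Key}. It is nonnegative on $\bar R$ and positive on $\fb_1\ne0$. These conditions can be tested on finitely many generators, so they define a neighborhood $U$ of $w$ in the topology of Section \ref{sec.Valuations}. Every valuation in $U$ is nontrivial and has center in $\nu^{-1}(Z\cap S)$.

Suppose first that $\pi(w)=1/b$. Then $w$ is discrete and $A_w$ is finite. By Lemma \ref{lem.Weights}(d), we have $w=\frac lb\ord_F$ for a divisor $F$ over $S^\nu$ and an integer $l\ge1$. Proposition \ref{prop.Key} gives
\[
l\cdot a(F;S^\nu,\Delta_S)\le1-b(1-a)\le a ,
\]
where the second inequality uses $a\le1$. This implies the assertion.

Suppose now that $\pi(w)=0$, so that $a_w\le a-1$. If $a<1$, then Theorem \ref{thm.Approximation} yields a divisorial $w'\in U$ with $a_{w'}<0$, and we are done. If $a=1$, choose $0\ne g\in\fb_1$. For every $c>0$ we have $a_w<c\,w(g)$. By Theorem \ref{thm.Approximation}, the same inequality holds for some divisorial valuation in $U$. Then $(S^\nu,\Delta_S+c\Div g)$ is not log canonical for any $c>0$, contrary to our assumption.
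\end{proof}

\begin{corollary}\label{cor.Precise}
Theorem B holds.
\end{corollary}

\begin{proof}
Theorem \ref{thm.Inversion} gives the ``only if'' part of (a) and the inequality $\ge$ in (b). The converses follow from Lemma \ref{lem.EasyAdjunction}.
\end{proof}

\subsection{Singularities in families}

\begin{theorem}\label{thm.Families}
Let $(X,\Delta)$ be a pair and let $f:X\to T$ be a flat morphism to a smooth curve. Suppose that a closed fiber $X_0$ is a normal variety not contained in $\Supp\Delta$, and that $(X_0,\Delta|_{X_0})$ is $\eps$-lc for some $0\le\eps\le1$.
\begin{itemize}
\item[(a)] Every divisor $E\ne X_0$ over $X$ whose center meets $X_0$ satisfies $a(E;X,X_0+\Delta)\ge\eps$.
\item[(b)] If $f$ is proper, then the geometric generic fiber $(X_{\bar\eta},\Delta_{\bar\eta})$ is $\eps$-lc.
\end{itemize}
\end{theorem}

\begin{proof}
Since $X_0$ is Cartier and normal, $X$ is smooth at the codimension one points of $X_0$. Hence the different is $\Delta|_{X_0}$, and (a) follows from Theorem \ref{thm.Inversion}.

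For (b), shrink $T$ around $0$ so that all geometric fibers are normal and integral. Let $E$ be a prime divisor on a normal variety $Y$ that is proper and birational over $X_{\bar\eta}$. Both $Y$ and $E$ are defined over a finite, possibly inseparable, extension of $k(T)$. Let $T'$ be the normalization of $T$ in that extension. Put $X'=X\times_TT'$ and let $\Delta'$ be the pullback of $\Delta$.

The variety $X'$ is normal. The divisor $K_{X'/T'}+\Delta'$ is the pullback of $K_{X/T}+\Delta$, as one checks on the smooth locus of $f$. The fiber of $(X',\Delta')$ over a point $0'$ above $0$ is again $(X_0,\Delta|_{X_0})$.

The divisor $E$ descends to a divisor $E'$ over $X'$ that dominates $T'$. The descended models of $Y$ and $E$ are smooth over $k(T')$ at the generic point of $E'$, since this holds after passing to the algebraic closure. Therefore
\[
a(E;X_{\bar\eta},\Delta_{\bar\eta})=a(E';X',\Delta')=a(E';X',X'_{0'}+\Delta').
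\]
By properness the center of $E'$ meets $X'_{0'}$, and so (a) applies.
\end{proof}

\begin{corollary}\label{cor.Canonical}
Theorem A holds.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.QCartier}, $K_X$ is $\bQ$-Cartier on a neighborhood of $X_0$. If $f$ is proper, this neighborhood contains the preimage of a neighborhood of $0$. Now apply Theorem \ref{thm.Families} with $\Delta=0$ and $\eps=1$.
\end{proof}

By Remark \ref{rem.Uniform}, the next statement contains Theorem C.

\begin{corollary}\label{cor.Terminal}
With assumptions as in Theorem A, suppose that $X_0$ is terminal and uniformly klt. Then $X$ is terminal at every point of $X_0$. If $f$ is proper, then $X_{\bar\eta}$ is terminal.
\end{corollary}

\begin{proof}
As above, we may assume that $K_X$ is $\bQ$-Cartier. Let $E$ be an exceptional divisor over $X$ whose center $Z$ meets $X_0$. We know that $a(E;X,X_0)\ge1$. If $Z\subseteq X_0$, then $a(E;X,0)\ge2$, because $X_0$ is Cartier.

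Otherwise $a(E;X,0)=a(E;X,X_0)$, and $Z\cap X_0$ has codimension at least two in $X_0$. If this log discrepancy were $1$, then Theorem \ref{thm.Inversion} would give an exceptional divisor $F$ over $X_0$ with $a(F;X_0,0)\le1$. This is impossible, as $X_0$ is terminal. The statement about $X_{\bar\eta}$ follows by applying the same argument after the base change in the proof of Theorem \ref{thm.Families}(b).
\end{proof}

\appendix
\section{Auxiliary statements}

The arguments in this appendix are standard. We include them to make clear that they do not need resolution beyond dimension two.

\begin{lemma}\label{lem.Izumi}
In the situation of Notation \ref{not.Local}, there is a valuation $v_0$ of $k(S)$ that is nonnegative on $\bar R$ and satisfies $v_0(\fb_j)\ge j$ for all $j$.
\end{lemma}

\begin{proof}
Fix a closed point $x\in Z\cap S$, with maximal ideal $\fm\subset R$. Take a proper birational model of $X$ containing $E$, and a regular alteration $Y$ of that model \cite{dJ96}. Let $E'\subset Y$ be a prime divisor dominating $E$, and let $y\in E'$ be a closed point over $x$. Since $Y$ is regular, we have $\ord_E\le\ord_{E'}\le\ord_y$ on $R$.

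The restriction of $\ord_y$ to $k(X)$ is a divisorial valuation centered at $x$. The local ring $R_\fm$ is normal and excellent, hence analytically irreducible. By the Izumi--Rees theorem \cite{Ree89}, such a valuation is bounded by a constant multiple of the $\fm$-adic order. So there is $c>0$ with $\fa_j\subseteq\fm^{\lceil j/c\rceil}$ for all $j\ge0$. Now take any divisorial valuation $v_0$ of $k(S)$ centered at $x$, scaled so that $v_0(\fm\bar R)\ge c$.
\end{proof}

\begin{lemma}\label{lem.EasyAdjunction}
Let $(X,S+\Delta)$ be as in Theorem B, and let $F$ be a divisor over $S^\nu$. Then there is an exceptional divisor $E$ over $X$, with the same image in $X$ as $F$, such that $a(E;X,S+\Delta)=a(F;S^\nu,\Delta_S)$.
\end{lemma}

\begin{proof}
The center of $F$ has codimension one on some blowup of $S$. That blowup is the strict transform $S_Y$ of $S$ in a blowup $Y$ of $X$. Let $y$ be the generic point of the center of $F$ on $S_Y$; it has codimension two in $Y$.

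By resolution for excellent surfaces \cite{Lip78}, we may replace $Y$ by a higher normal model so that the following holds near $y$. The variety $Y$ is regular, and the crepant pullback of $S+\Delta$ is $S_Y+\delta D$, where $S_Y$ and $D$ are regular and meet transversally at $y$. Then $a(F;S^\nu,\Delta_S)=1-\delta$. The divisor $E$ obtained by blowing up $y$ has log discrepancy $2-1-\delta$.
\end{proof}

\begin{lemma}\label{lem.QCartier}
With assumptions as in Theorem A, $K_X$ is $\bQ$-Cartier near $X_0$.
\end{lemma}

\begin{proof}
Two-dimensional canonical singularities are Gorenstein \cite[Theorem 2.29]{Kol13}. So $X$ is Gorenstein at every $x\in X_0$ with $\dim\sO_{X,x}\le3$. For any other $x\in X_0$, let $V$ and $V_0$ be the punctured spectra of $\sO_{X,x}$ and $\sO_{X_0,x}$. Choose $m$ so that $mK_{X_0}$ is Cartier. If $\omega_X^{[m]}$ is invertible along $V_0$, then its restriction to $V_0$ is trivial, since it agrees with $\omega_{X_0}^{[m]}$ in codimension one.

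Suppose that the generic fiber is $\bQ$-Gorenstein. If the closed locus where $K_X$ is not $\bQ$-Cartier meets $X_0$, then it has a generic point $x\in X_0$. After replacing $m$ by a multiple, $\omega_X^{[m]}$ is invertible on $V$ and trivial on $V_0$. For an excellent normal local ring of characteristic $p$ and dimension at least four, the kernel of $\operatorname{Pic}V\to\operatorname{Pic}V_0$ is torsion \cite[Theorem 0.1]{BdJ14}. Hence $K_X$ is $\bQ$-Cartier at $x$, a contradiction.

Suppose instead that $X_0$ is $S_3$. Let $x$ be a generic point of the locus in $X_0$ where $\omega_X^{[m]}$ is not invertible. Let $M$ be the stalk of $\omega_X^{[m]}$ at $x$, let $\fm$ be the maximal ideal, and let $t$ be an equation of $X_0$. We have an exact sequence
\[
0\to H^1_\fm(M/tM)\to H^2_\fm(M)\xrightarrow{\ t\ }H^2_\fm(M)\to H^2_\fm(M/tM)=H^1(V_0,\sO_{V_0})=0 .
\]
As $M$ is $S_2$ of dimension at least three, $H^2_\fm(M)$ has finite length \cite[Expos\'e VIII]{SGA2}. So it vanishes by Nakayama's lemma, and $M/tM$ has depth at least two. Therefore $M/tM=H^0(V_0,\sO_{V_0})=\sO_{X_0,x}$. Then $M$ is free, which is again a contradiction.
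\end{proof}

\end{document}
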